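\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Sharp thresholds and diameters]{Sharp thresholds for stabilisers
and the diameter of symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Keevash and Lifshitz bounded the diameter of Cayley graphs of the alternating
group $A_n$ whose generating set has density at least $e^{-cn}$. We consider the
same problem at all densities. Our main result is that every connected Cayley
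graph of $A_n$ or $S_n$ has diameter at most $n^{O(\log n)}$. This improves the
bound $n^{O(\log^3 n\log\log n)}$ of Helfgott and Seress, and the proof does not
use the classification of finite simple groups. We also prove Babai's conjectured
polynomial bound for generating sets of size at least $\exp(n/\log^K n)$, and we
determine the largest possible diameter up to a constant factor at every density
$e^{-O(n)}$. The main tool is a sharp threshold inequality for the sets that can
be fixed pointwise by a short word.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ generate a finite group $G$. Throughout we assume $1\in A=A^{-1}$, so the
diameter $\diam(G,A)$ of the Cayley graph is the least $t$ with $A^t=G$. Babai's
conjecture \cite{BS92} asserts that $\diam(G,A)\le(\log|G|)^{O(1)}$ when $G$ is
non-abelian and simple. For $A_n$ and $S_n$ this asks for a bound polynomial in
$n$. Babai and Seress \cite{BS88} proved the bound
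$\exp((1+o(1))\sqrt{n\log n})$, and Helfgott and Seress \cite{HS} reduced it to
\begin{equation}\label{eq:HS}
\exp\big(O(\log^4 n\log\log n)\big),
\end{equation}
using the classification of finite simple groups. As far as we know,
\eqref{eq:HS} has not been improved since (see \cite{Hel,EMST}).

Much more is known under hypotheses on $A$. The diameter is polynomial if some
non-identity element of $A$ fixes many points \cite{BBS,BGHHSS}, and normal sets
are well understood \cite{LS}. Closest to this paper is the work of Keevash and
Lifshitz \cite{KL}, who asked how the diameter depends on the density
$\mu(A)=|A|/|A_n|$. They deduced the following from a hypercontractive inequality
for global functions on $S_n$.

\begin{thm}[{\cite[Theorem 1.1]{KL}}]\label{thm:KL}
There are constants $c,C>0$ with the following property. If $\eps>1/\log n$ and
$A$ generates $A_n$ with $\mu(A)\ge e^{-cn^{1-\eps}}$, then
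$\diam(A_n,A)\le 8\eps^{-1}+C\eps^{-2}\log_n^2(1/\mu(A))$.
\end{thm}

Their method meets a barrier near density $2^{-n}$, where the subgroup
$S_{n/2}\times S_{n/2}$ is global but does not grow. We pass this barrier with a
different use of Fourier analysis, which is applied to families of subsets of
$[n]$ rather than to sets of permutations.

\subsection{Results for general Cayley graphs}

We state three results, in order of increasing density. Logarithms are natural
unless a base is shown.

\subsubsection*{Diameter}
Our main theorem makes no assumption on the size of $A$.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ so that if $A$ generates $G\in\{A_n,S_n\}$ then
\[ \diam(G,A)\le n^{C\log n}. \]
\end{thm}

Thus the exponent $\log^4n\log\log n$ in \eqref{eq:HS} can be replaced by
$\log^2 n$. The proof is elementary. In particular it avoids the classification,
which was one of the goals proposed by Helfgott \cite{Hel}.

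\subsubsection*{Growth}
Theorem \ref{thm:KL} gives a polynomial bound when $|A|\ge e^{-cn}|A_n|$. We
obtain one for far smaller sets, including all sets of size exponential in $n$.

\begin{thm}\label{thm:poly}
There is an absolute constant $C$ so that if $K\ge0$, $n\ge n_0(K)$ and $A$
generates $G\in\{A_n,S_n\}$ with $|A|\ge\exp(n/\log^Kn)$, then
$\diam(G,A)\le n^{C(K+1)}$.
\end{thm}

\subsubsection*{Dense sets}
At density $e^{-L}$ with $L=O(n)$, the extremal diameter has order
\[ \Phi(n,L):=1+\frac{L^2}{\log n\,\log(2+n/L)}. \]

\begin{thm}\label{thm:dense}
There is an absolute constant $C$ so that if $L\ge1$ and $A$ generates $A_n$ with
$|A|\ge\max(e^{-L}n!,e^n)$, then
\[ \diam(A_n,A)\le Ce^{CL/n}\,\Phi(n,L). \]
Conversely, if $K\ge1$, $n$ is large and $1\le L\le Kn$, then some generating set
$A$ of $A_n$ has $|A|\ge e^{-L}n!$ and $\diam(A_n,A)=\Omega_K(\Phi(n,L))$.
\end{thm}

In the setting of Theorem \ref{thm:KL} this replaces $\eps^{-2}$ by $\eps^{-1}$,
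which is optimal. For example, at density $e^{-\Theta(n)}$ the largest diameter is
$\Theta(n^2/\log n)$, whereas Theorem \ref{thm:KL} gives $O(n^2)$ in the part of
this range that it covers. At density $n^{-o(n)}$ we get $n^{2+o(1)}$.

\subsection{Sharp thresholds in symmetric groups}

We now describe the analytic input to Theorem \ref{thm:main}. The following notion
records whether a short word looks like a $3$-cycle on a given set of points.

\begin{defn}
Let $T=(x,y,z)$ be a triple of distinct points of $[n]$, and let
$\Lambda\sub[n]$ be disjoint from $T$. We call $(T,\Lambda)$ \emph{$t$-good} if
some $g\in A^t$ fixes $\Lambda$ pointwise and sends $(x,y,z)$ to $(y,z,x)$. We
write $p(j,t)$ for the proportion of pairs $(T,\Lambda)$ with $|\Lambda|=j$ that
are $t$-good.
\end{defn}

Goodness is preserved by shrinking $\Lambda$. It is also preserved by conjugation,
at an \emph{additive} cost in length. Together these force a sharp threshold in
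$|\Lambda|$.

\begin{thm}\label{thm:threshold}
Let $n$ be large, let $1\le k\le j\le m\le n-3$, and suppose that $A\sub S_n$
generates a $(k+3)$-transitive group. Then for every $t$,
\[ p(m,t)^2\,\big(1-p(j,\,t+2n^{2k+11})\big)\le 8(j/m)^k. \]
\end{thm}

To prove Theorem \ref{thm:main} we take $k$ of order $\log n$ and repeat the
following step. If almost all pairs are good at size $j$, then a typical $j$-tuple
can be sent to most other $j$-tuples. By counting, a polynomially small proportion
of pairs is then good at size $(1+2w)j$, where $w$ has order $\log j/\log n$. By
Theorem \ref{thm:threshold}, almost all pairs are good at size $(1+w)j$. The step
multiplies lengths by $j^{O(1)}$, so doubling $j$ costs a factor $n^{O(1)}$.

Several ingredients are borrowed. Short random walks were used as substitutes for
random permutations by Babai, Beals and Seress \cite{BBS}. Passing from the orbit
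of a long tuple to a large setwise stabiliser is a step in the proof of Helfgott
and Seress \cite{HS}, who built on Pyber \cite{Pyb}. We find $3$-cycles by the
classical argument of Bochert \cite{Boc}. The principle that symmetry produces
sharp thresholds is due to Friedgut and Kalai \cite{FK} and Bourgain and Kalai
\cite{BK}. The new point is to apply that principle to stabilisers, in place of
the descent to proper subgroups in \cite{HS}.

\subsection{Further developments}

Eberhard, Maini, Sabatini and Tracey \cite{EMST} proved, using the classification,
that a transitive group $G\le S_n$ has diameter $O(n^{32+7\theta})$ for every
generating set. Here $\theta$ is the maximum of $1$ and the ratios
$\log\diam(H)/\log d(H)$ over the non-abelian composition factors $H$ of $G$,
where $\diam(H)$ is the largest diameter of a connected Cayley graph of $H$ and
$d(H)$ is the least degree of a faithful permutation representation. In their
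estimates the non-alternating factors contribute $O((\log\log n)^2)$ to $\theta$.
Theorem \ref{thm:main} therefore gives diameter $n^{O(\log n)}$ for all transitive
groups of degree $n$.

We do not prove Babai's conjecture for $A_n$. It is equivalent to the upper bound
in Theorem \ref{thm:dense} without the hypothesis $|A|\ge e^n$. Our argument costs
$n^{\Theta(\log n)}$ in two places: in the iteration, and in the random walk on
$k$-tuples. The second seems the more serious. The proof uses only that
$\langle A\rangle$ is $O(\log n)$-transitive (see Theorem \ref{thm:3cycle}), so it
recovers, up to the constant, Wielandt's elementary bound \cite{Wie} on the degree
of transitivity of groups not containing $A_n$. A version with $k=o(\log n)$ would
improve that bound.

\subsection{Organisation of the paper}

Part 1 collects the tools and proves Theorem \ref{thm:threshold}. Part 2 proves
Theorems \ref{thm:main}, \ref{thm:poly} and \ref{thm:dense}, in that order.

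\part{Sharp thresholds}

This part contains three standard lemmas, followed by the proof of the threshold
inequality. In the rest of the paper $n$ is sufficiently large, as bounded $n$ can
be absorbed in the constants. Permutations act on the left, and the \emph{length}
of $g$ is the least $t$ with $g\in A^t$. We write $[n]_k$ for the set of
$k$-tuples of distinct points and $(n)_k=n(n-1)\cdots(n-k+1)$ for its size.

\section{Preliminaries}

\subsection{Random walks on tuples}

We use the following form of the random walk lemma of \cite{BBS,HS}.

\begin{lem}\label{lem:walk}
Suppose that $A\sub S_n$ generates a $k$-transitive group. Then any $I\in[n]_k$ is
sent to any $J\in[n]_k$ by some element of $A^{n^k}$. Moreover, there is a random
element $u$ of $A^{n^{2k+5}}$ such that
\[ \big|(n)_k\,\PP(uI=J)-1\big|\le n^{-2k}\qquad\text{for all }I,J\in[n]_k. \]
\end{lem}

\begin{proof}
The Schreier graph on $[n]_k$ is connected and has $N\le n^k$ vertices, which
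gives the first statement. A minimal generating subset of $A$ has at most
$\log_2n!$ elements. Adding inverses gives a symmetric generating set of size
$d\le n^2$. The lazy random walk on its Schreier graph is a walk on a connected
$d$-regular multigraph with $N$ vertices, so its non-trivial eigenvalues lie in
$[0,1-1/(2dN^2)]$. After $n^{2k+5}\ge 2dN^2\cdot 3k\log n$ steps, every transition
probability is within $n^{-3k}$ of $1/N$. Let $u$ be the product of these steps.
\end{proof}

\subsection{Bochert's argument}

The next lemma is the argument of \cite{Boc}, stated for sets.

\begin{lem}\label{lem:bochert}
Let $|\Sigma|=|\Sigma'|=M$, and let $B$ be a set of more than
$M!/\lceil M/2\rceil!$ bijections from $\Sigma$ to $\Sigma'$. Then
$(B^{-1}B)^4\sub\Sym(\Sigma)$ contains a $3$-cycle.
\end{lem}

\begin{proof}
Let $X\sub\Sigma$ be a smallest set on which the members of $B$ have distinct
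restrictions. Then $(M)_{|X|}\ge|B|>(M)_{\lfloor M/2\rfloor}$, so $|X|>M/2$. By
minimality, two members of $B$ agree on $\Sigma\sm X$. This gives a non-identity
$g\in B^{-1}B$ supported in $X$. Let $x$ be a point moved by $g$. By minimality
again, some non-identity $h\in B^{-1}B$ fixes $X\sm\{x\}$ pointwise, and $h$ moves
$x$ by the choice of $X$. The supports of $g$ and $h$ meet exactly in $x$, so
their commutator is a $3$-cycle.
\end{proof}

\subsection{The spectrum of the slice}

Let $\phi$ be a real function on the $m$-subsets of an $N$-set. For $i\le m$ and
an $i$-set $S$, let $\phi_i(S)$ be the average of $\phi$ over the $m$-sets
containing $S$. Norms and variances are taken under the uniform measure.

\begin{lem}\label{lem:slice}
If $1\le k\le j\le m\le N$ then
$\Var\phi_j\le N^{2k}\Var\phi_k+(j/m)^k\Var\phi$.
\end{lem}

\begin{proof}
The space of functions on $m$-sets is the orthogonal sum of pairwise
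non-isomorphic irreducible $S_N$-modules $V_d\cong S^{(N-d,d)}$, for
$0\le d\le\min(m,N-m)$ (see \cite{Jam}). For any distinct points
$x_1,y_1,\dots,x_d,y_d$, the module $V_d$ contains
\[ \psi(\Lambda)=\prod_{a=1}^d\big(1_{x_a\in\Lambda}-1_{y_a\in\Lambda}\big). \]
The map $\phi\mapsto\phi_i$ is equivariant. By Schur's lemma it sends the $V_d$ to
mutually orthogonal spaces, and it multiplies squared norms on $V_d$ by a constant
$\theta_d(i)$. Thus
\[ \Var\phi_i=\sum_{d\ge1}\theta_d(i)\,\|\phi^{=d}\|_2^2, \]
where $\phi^{=d}$ is the projection of $\phi$ on $V_d$.

We compute $\theta_d(i)$ from $\psi$. If an $i$-set $S$ contains both or neither
of some pair $\{x_a,y_a\}$, then $\psi_i(S)=0$, in the second case by swapping
$x_a$ and $y_a$. Otherwise, a random $m$-set containing $S$ avoids the other $d$
points of the pairs with probability $(N-m)_d/(N-i)_d$. So in all cases
$\psi_i(S)=\psi(S)(N-m)_d/(N-i)_d$. The mean of $\psi^2$ over $i$-sets is
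$2^d(i)_d(N-i)_d/(N)_{2d}$, and likewise over $m$-sets. Hence
\[ \theta_d(i)=\frac{(i)_d\,(N-m)_d}{(m)_d\,(N-i)_d}. \]
For $d\le k$ we have $\theta_d(j)\le1\le N^{2k}\theta_d(k)$. For $d>k$ we have
$\theta_d(j)\le(j/m)^d\le(j/m)^k$. Summing over $d$ proves the lemma.
\end{proof}

\section{The threshold inequality}

The idea is to average the indicator function of the good pairs over a random
conjugation. This almost removes its components of degrees $1,\dots,k$, and
passing to subsets damps the remaining components.

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
Write $p=p(m,t)$, which we may assume is positive, and $t_0=n^{2k+11}$. Let
$u\in A^{t_0}$ be the random element given by Lemma \ref{lem:walk} for
$(k+3)$-tuples. Fix a triple $T$. For each $m$-subset $\Lambda$ of $[n]\sm T$, put
\[ \phi(\Lambda)=\PP_u\big((uT,u\Lambda)\text{ is $t$-good}\big)\in[0,1]. \]

For a triple $T'$ and a disjoint $k$-set $S'$, let $F(T',S')$ be the probability
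that $(T',\Lambda')$ is $t$-good, where $\Lambda'$ is a uniformly random $m$-set
containing $S'$ and disjoint from $T'$. The mean of $F$ is $p$, and for every
$k$-set $S\sub[n]\sm T$ we have $\phi_k(S)=\E_uF(uT,uS)$. The pair $(uT,uS)$ is
uniformly distributed up to a relative error $n^{-2k}$, so
$|\phi_k(S)-p|\le n^{-2k}p$. Therefore $\E\phi_j=\E\phi_k\ge p/2$ and
$\Var\phi_k\le n^{-4k}$. Lemma \ref{lem:slice}, with $N=n-3$, gives
\[ \Var\phi_j\le n^{-2k}+(j/m)^k\le2(j/m)^k. \]
By Chebyshev's inequality, $\phi_j$ vanishes on a proportion at most
$8p^{-2}(j/m)^k$ of the $j$-subsets of $[n]\sm T$.

Now suppose $\phi_j(S)>0$. Then there are $\Lambda\supseteq S$, $u\in A^{t_0}$ and
$g\in A^t$ such that $g$ shows $(uT,u\Lambda)$ to be $t$-good. The element
$u^{-1}gu$ shows that $(T,S)$ is $(t+2t_0)$-good. As $T$ was arbitrary, the
theorem follows.
\end{proof}

\part{Applications}

Section \ref{sec:diam} deduces our main theorem from the threshold inequality.
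Section \ref{sec:growth} proves a growth result for large sets, which gives the
polynomial bound. Sections \ref{sec:dense} and \ref{sec:sharp} contain the upper
and lower bounds for dense sets.

\section{The diameter of Cayley graphs}\label{sec:diam}

In this section we prove the following statement, and first check that it implies
Theorem \ref{thm:main}.

\begin{thm}\label{thm:3cycle}
Let $n$ be large and $k=\lceil1000\log n\rceil$. If $A\sub S_n$ generates a
$(k+3)$-transitive group, then there is a $3$-cycle of length at most
$n^{2200\log n}$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Both $A_n$ and $S_n$ are $(k+3)$-transitive, so some $3$-cycle has length
$\ell\le n^{2200\log n}$. Conjugating it by means of Lemma \ref{lem:walk}, we see
that every $3$-cycle has length at most $\ell+2n^3$. Every even permutation is a
product of at most $n$ $3$-cycles, and if $G=S_n$ then $A$ contains an odd
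permutation. So $\diam(G,A)\le n(\ell+2n^3)+1$.
\end{proof}

\subsection{The iteration}

We alternate Theorem \ref{thm:threshold} with the following lemma, which enlarges
the sets at the price of a much smaller probability of being good.

\begin{lem}\label{lem:extend}
Suppose that $j$ is large, $j\le n-3$ and $p(j,t)\ge1-j^{-5}$. Let $j\le M\le n$
satisfy $2n^{M-j}<\lceil M/2\rceil!$. Then for at least half of the $M$-sets
$\Sigma$, some element of $A^{16jt}$ preserves $\Sigma$ and induces a $3$-cycle on
it.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:3cycle}]
Put $t_0=n^{2k+11}$. Call $(j,t)$ \emph{admissible} if
\[ k\le j\le n-3,\qquad t\ge t_0,\qquad p(j,t)\ge1-j^{-5}. \]
By the first statement of Lemma \ref{lem:walk} we have $p(k,t_0)=1$, so $(k,t_0)$
is admissible.

Given an admissible pair $(j,t)$, let
\[ s=\Big\lfloor\frac{j\log j}{20\log n}\Big\rfloor. \]
As $1000\log n\le j\le n$, we have $3\le s\le j/20$ and
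$s\ge j\log j/(40\log n)$. If $j\le M\le j+3s$ then
\[ 2n^{M-j}\le2j^{3j/20}<\lceil j/2\rceil!\le\lceil M/2\rceil!, \]
so Lemma \ref{lem:extend} applies to every such $M$ with $M\le n$.

If $j+2s+3>n$, we take $M=n$. This gives a $3$-cycle in $A^{16jt}$, and we stop.

Otherwise, let $m=j+2s$ and $M=m+3\le2j$. Half of the $M$-sets $\Sigma$ contain a
triple $T$ such that $(T,\Sigma\sm T)$ is $16jt$-good, so
\[ p(m,16jt)\ge\frac1{2M^3}\ge\frac1{16j^3}. \]
Let $j'=j+s$ and $t'=j^2t\ge16jt+2t_0$. We have
\[ (j'/m)^k\le\exp\Big(-\frac{ks}{2j}\Big)\le j^{-12}. \]
By Theorem \ref{thm:threshold},
\[ 1-p(j',t')\le8\,(16j^3)^2j^{-12}\le(2j)^{-5}\le(j')^{-5}. \]
Thus $(j',t')$ is admissible, and we repeat the step with this pair.

The process stops, since $j$ increases. In each step
$\log(j'/j)\ge s/(2j)\ge\log j/(80\log n)$, so
\[ t'/t=j^2\le(j'/j)^{160\log n}. \]
The product of these bounds telescopes, so the last admissible pair has
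$t\le t_0\,n^{160\log n}$. The $3$-cycle found has length at most
$16nt\le n^{2200\log n}$.
\end{proof}

\subsection{Orbits of tuples}

It remains to prove Lemma \ref{lem:extend}. We first show that its hypothesis
makes most orbits of $j$-tuples large.

\begin{lem}\label{lem:orbits}
Suppose that $j$ is large, $j\le n-3$ and $p(j,t)\ge1-j^{-5}$. Then at least half
of the tuples $I\in[n]_j$ satisfy $|A^{2jt}I|\ge(n)_j/2$.
\end{lem}

\begin{proof}
Call a $(j+3)$-set $\Sigma$ \emph{full} if $(T,\Sigma\sm T)$ is $t$-good for every
triple $T$ in $\Sigma$. By a union bound, a uniformly random $(j+3)$-set fails to
be full with probability at most $(j+3)^3j^{-5}$.

Choose $I$ and $J=(y_1,\dots,y_j)$ independently and uniformly from $[n]_j$. Put
$I_0=I$. For $1\le i\le j$ let $I_i=\tau_iI_{i-1}$, where $\tau_i$ transposes
$y_i$ and the $i$th entry of $I_{i-1}$, or is the identity if these are equal.
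Then $I_i$ agrees with $J$ in its first $i$ entries, so $I_j=J$.

The entries of $I_{i-1}$, together with $y_i$, form a set of at most $j+1$ points.
Extend it uniformly at random to a $(j+3)$-set $\Sigma_i$. The law of this
construction is invariant under $S_n$, so each $\Sigma_i$ is uniformly
distributed. Hence all of $\Sigma_1,\dots,\Sigma_j$ are full with probability at
least $1-j(j+3)^3j^{-5}\ge3/4$.

Suppose that $\Sigma_i$ is full and $\tau_i\ne1$. Multiply $\tau_i$ by the
transposition of two of the added points of $\Sigma_i$. The result is a product of
two $3$-cycles of $\Sigma_i$, and it still sends $I_{i-1}$ to $I_i$. Each of these
$3$-cycles is induced by an element of $A^t$ preserving $\Sigma_i$, so
$I_i\in A^{2t}I_{i-1}$. We conclude that $\PP(J\in A^{2jt}I)\ge3/4$. The lemma
follows by Markov's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:extend}]
A random $j$-tuple inside a random $M$-set is uniformly distributed. So by Lemma
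\ref{lem:orbits}, at least half of the $M$-sets $\Sigma$ contain a tuple $I$ with
$|A^{2jt}I|\ge(n)_j/2$. For such $\Sigma$, the elements of $A^{2jt}$ have at least
$(n)_j/2$ distinct restrictions to $\Sigma$. There are $\binom nM$ possible images
of $\Sigma$. So for some $\Sigma'$, the set $B$ of restrictions with image
$\Sigma'$ satisfies
\[ |B|\ge\frac{(n)_j\,M!}{2\,(n)_M}\ge\frac{M!}{2n^{M-j}}
   >\frac{M!}{\lceil M/2\rceil!}. \]
By Lemma \ref{lem:bochert}, $(B^{-1}B)^4$ contains a $3$-cycle. It is induced by
an element of $A^{8\cdot2jt}$ that preserves $\Sigma$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Growth of large sets}\label{sec:growth}

Here we prove Theorem \ref{thm:poly}. We use the following result of Babai, Beals
and Seress \cite{BBS}: if $A$ generates $G\in\{A_n,S_n\}$ and contains a
non-identity element moving at most $n/4$ points, then $\diam(G,A)=O(n^9)$. The
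next lemma shows that a large set grows until such an element appears.

\begin{lem}\label{lem:growth}
Let $K\ge0$ and $n\ge n_0(K)$, and let $A$ generate $G\in\{A_n,S_n\}$ with
$\log|A|\ge n/\log^Kn$. If every non-identity element of $A^{n^{11}}$ moves more
than $n/4$ points, then
\[ \log|A^{n^{13}}|\ge\sqrt{\log n}\,\log|A|. \]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Apply Lemma \ref{lem:growth} to $A^{n^{13i}}$ for $i=0,1,2,\dots$. Since
$\log|G|<n\log n$, its conclusion cannot hold $\lceil2K+2\rceil$ times in
succession. So some non-identity element of length at most $t=n^{13(2K+3)}$ moves
at most $n/4$ points. Applying \cite{BBS} to $A^t$ gives
$\diam(G,A)=O(tn^9)$.
\end{proof}

There are three steps in the proof of the lemma. The first adapts the use of
centralisers in \cite{HS}, and the third is Babai's splitting argument \cite{Bab},
in the form for sets introduced in \cite{HS}.

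\begin{proof}[Proof of Lemma \ref{lem:growth}]
Write $\lambda=\log|A|$, $r=\lceil32(K+2)\log\log n\rceil$ and $B=A^{n^9+1}$. Let
$u\in A^{n^9}$ be the random element given by Lemma \ref{lem:walk} for pairs.

\emph{Step 1: if $g$ moves more than $n/4$ points, then
$|\{bgb^{-1}:b\in B\}|\ge e^{\lambda/2r}$.}

Consider any subgroup of $S_n$, with $q$ orbits, and adjoin to it $g'=u^{-1}gu$.
Let $P$ be an orbit with $|P|\le n/2$, and fix $x\in P$. We have $g'x\notin P$
whenever $u(x,y)=(z,gz)$ for some $y\notin P$ and some $z$ moved by $g$. These
events are disjoint, so
\[ \PP(g'x\notin P)\ge\frac n2\cdot\frac n4\cdot\frac1{2n^2}=\frac1{16}. \]
At least $q-1$ orbits have size at most $n/2$. So for some choice of $u$, at least
$(q-1)/16$ orbits are merged with others, and the number of orbits falls by at
least $(q-1)/32$.

Starting from the trivial group and repeating this $r$ times, we obtain conjugates
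$g_1,\dots,g_r$ of $g$ by elements of $A^{n^9}$ that generate a group with
$q\le1+n/\log^{K+2}n$ orbits. A permutation commuting with every $g_i$ is
determined by its values at one point of each orbit. So there are at most
$n^q\le e^{\lambda/2}$ such permutations. Hence the map
$a\mapsto(ag_ia^{-1})_{i\le r}$ takes at least $e^{\lambda/2}$ values on $A$, and
one of its coordinates takes at least $e^{\lambda/2r}$ values.

\emph{Step 2: with $f=\min(n,\lfloor\lambda/r^2\rfloor)$, every set $\Lambda$ of
at most $f$ points is fixed pointwise by a non-identity element of $A^{n^{11}}$.}

We have $\log(en/f)\le(K+1)\log\log n\le r/32$, so
$\binom ni\le(en/f)^f\le e^{\lambda/32r}$ for all $i\le f$. Put
$\ell=\lfloor\lambda/(4r\log n)\rfloor$. Suppose that $g\ne1$ has length
$t\le n^{11}$ and fixes $\Lambda'\sub\Lambda$ pointwise, and let
$X\sub\Lambda\sm\Lambda'$ have at most $\ell$ points.

By Step 1 there are at least $e^{\lambda/2r}$ elements $b\in B$ giving distinct
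conjugates $bgb^{-1}$. Among these, at least
$e^{\lambda/2r-\lambda/32r}>n^\ell$ have the same image set $b\Lambda'$. Let $b_0$
be one of them. For these $b$, the elements $b_0^{-1}bgb^{-1}b_0$ are distinct and
fix $\Lambda'$ pointwise. Two of them agree on $X$. Their quotient is a
non-identity element that fixes $\Lambda'\cup X$ pointwise and has length at most
$2t+8(n^9+1)$.

We begin with $\Lambda'=\emptyset$ and any non-identity $g\in A$. The number of
repetitions needed to exhaust $\Lambda$ is at most
$\lceil f/\ell\rceil\le1+8(\log n)/r\le\log_2n$. So all lengths remain at most
$n(8n^9+9)\le n^{11}$. This proves Step 2. It also shows that $f<n$, and so
$f=\lfloor\lambda/r^2\rfloor$.

\emph{Step 3: if $|\Lambda|\le f/5$, then some point has at least $\sqrt n$ images
under the elements of $A^{n^{12}}$ that fix $\Lambda$ pointwise.}

Suppose not. Let $E$ be the set of pairs $(x,hx)$ with $hx\ne x$, where $h$ ranges
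over these elements, so that $|E|\le n^{3/2}$. Take independent copies
$u_1,\dots,u_5$ of $u$. The expected number of $I\in[n]_2$ with $u_iI\in E$ for
all $i$ is at most $n^2(2n^{-1/2})^5<1$. Fix $u_1,\dots,u_5$ for which there is no
such $I$. By Step 2, some non-identity $g\in A^{n^{11}}$ fixes
$\bigcup_iu_i^{-1}\Lambda$ pointwise. Each $u_igu_i^{-1}$ lies in $A^{n^{12}}$ and
fixes $\Lambda$ pointwise. So if $g$ moves $x$ then $u_i(x,gx)\in E$ for all $i$,
a contradiction.

To finish, let $d=\lfloor f/5\rfloor$. By Step 3 we can choose points
$x_1,\dots,x_d$ and sets $B_1,\dots,B_d\sub A^{n^{12}}$, each of size at least
$\sqrt n$, such that the elements of $B_i$ fix $x_1,\dots,x_{i-1}$ and send $x_i$
to distinct points. The products $b_1\cdots b_d$ with $b_i\in B_i$ are distinct, so
\[ \log|A^{n^{13}}|\ge\frac d2\log n\ge\frac{\lambda\log n}{20r^2}
   \ge\lambda\sqrt{\log n}. \qedhere \]
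\end{proof}

\section{Dense Cayley graphs}\label{sec:dense}

In this section we prove the upper bound in Theorem \ref{thm:dense}. If
$L\le n^{0.6}$ then Theorem \ref{thm:KL}, with $\eps=1/3$, gives diameter
$O(1+L^2/\log^2n)=O(\Phi(n,L))$. If $L\ge\frac1{10}n\log n$ then Theorem
\ref{thm:poly}, with $K=0$, gives diameter $n^{O(1)}\le e^{O(L/n)}$. So from now
on $A$ generates $A_n$,
\[ |A|\ge e^{-L}n!\qquad\text{and}\qquad n^{0.6}\le L\le\tfrac1{10}n\log n. \]

Call $W\sub[n]$ an \emph{$\ell$-cluster} if $|W|\ge3$ and every $3$-cycle
supported in $W$ has length at most $\ell$. If $W$ is an $\ell$-cluster and
$g\in A^t$, then $gW$ is an $(\ell+2t)$-cluster. We recall that $3$-cycles whose
supports form a connected hypergraph generate the alternating group on the union
of their supports. If they have length at most $\ell$ and involve at most nine
points, then each $3$-cycle on these points has length at most $9!\,\ell$. This
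has two consequences.
\begin{enumerate}
\item[(a)] If $|Z|\ge3$ and the $3$-cycles $(x\,y\,z)$ with $z\in Z$ have length
at most $\ell$, then $Z$ is a $(9!\,\ell)$-cluster.
\item[(b)] The union of an $\ell$-cluster $W$ with any number of $\ell$-clusters
that meet it is a $(9!\,\ell)$-cluster. Indeed, any three of its points can each
be joined to $W$ by a $3$-cycle of length at most $\ell$, and one more such
$3$-cycle in $W$ connects these.
\end{enumerate}

Our first lemma finds one large cluster. Write $\delta=\frac18e^{-7L/n}$, and note
that $\delta n\ge3$.

\begin{lem}\label{lem:cluster}
There is an $O(1)$-cluster of size at least $\delta n$.
\end{lem}

\begin{proof}
Let $X\sub[n]$ with $|X|\ge n/2$. Some left coset of $\Sym(X)$ contains at least
$e^{-L}|X|!$ elements of $A$, and $e^L<\lceil|X|/2\rceil!$. These elements agree
outside $X$, so Lemma \ref{lem:bochert} gives a $3$-cycle in $A^8$ supported in
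$X$. We can therefore choose $r=\lfloor n/6\rfloor$ disjoint triples
$T_1,\dots,T_r$ whose $3$-cycles lie in $A^8$.

Since $|A|\le(n-3r)!\prod_i|AT_i|$ and $(n)_{3r}\ge(n/2)^{3r}$, some $i$ has
$|AT_i|\ge(n/2)^3e^{-L/r}\ge\delta n^3$. Every triple in $AT_i$ gives a $3$-cycle
in $A^{10}$. At least $\delta n$ of these triples have the same first two entries,
so (a) applies.
\end{proof}

\begin{lem}\label{lem:points}
The Schreier graph of $A$ on $[n]$ has diameter $D\le5L/\log n$.
\end{lem}

\begin{proof}
We may assume $D\ge\sqrt n$. Let $S_0,\dots,S_D$ be the non-empty spheres about an
end of a longest geodesic. The sets $S_{i-1}\cup S_i\cup S_{i+1}$ have total size
at most $3n$, so at least $d=\lceil D/2\rceil$ of them have size at most $6n/D$.
This gives $d$ distinct points $x$ with $|Ax|\le6n/D$. Hence
$|A|\le(6n/D)^d(n-d)!$. As $(n)_d\ge(n/e)^d$, we obtain
$L\ge d\log(D/6e)\ge\frac15D\log n$.
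\end{proof}

Next we link up the translates of the large cluster.

\begin{lem}\label{lem:all}
Every $3$-cycle has length at most $\delta^{-O(1)}L/\log n$.
\end{lem}

\begin{proof}
Let $W$ be given by Lemma \ref{lem:cluster}. For $t\ge D$ the sets $gW$ with
$g\in A^t$ cover $[n]$. The components of their intersection graph define a
partition $\Gamma_t$ of $[n]$ into at most $1/\delta$ parts, which becomes coarser
as $t$ increases. So $\Gamma_t=\Gamma_{t+1}$ for some $t\le D+1/\delta$. Each
$a\in A$ maps each part of $\Gamma_t$ into a part of $\Gamma_{t+1}$, so this
partition is invariant under $A_n$. By primitivity it has only one part.

Thus the intersection graph is connected, and its vertices are $\ell$-clusters
with $\ell=O(D+1/\delta)$. Alternate vertices of a geodesic are disjoint sets, so
the graph has diameter at most $2/\delta$. By (b) and induction on $i$, the union
of the sets in any ball of radius $2^i$ is a $(9!)^{i+1}\ell$-cluster. Hence $[n]$
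is a $\delta^{-O(1)}\ell$-cluster, and Lemma \ref{lem:points} completes the proof.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:dense}]
By Lemma \ref{lem:all}, the diameter is at most $\delta^{-O(1)}nL/\log n$. This is
the required bound if $L\ge n/200$. So suppose $L\le n/200$. Then
$\delta\ge1/10$, and every $3$-cycle has length $O(L/\log n)$.

Let $W\ne[n]$ be an $O(1)$-cluster with $|W|\ge n/10$, and let $\sigma\in S_n$ be
uniformly random. Then
\[ \PP(\sigma W\cap W=\emptyset)\le(1-|W|/n)^{|W|}\le e^{-n/100}
   \le\tfrac12e^{-L}. \]
So $aW$ meets $W$ for at least half of the elements $a\in A$. By (b), the union
$W'$ of $W$ with these sets $aW$ is an $O(1)$-cluster. Writing $v=n-|W'|$, we have
\[ \tfrac12e^{-L}\le\PP(\sigma W\sub W')\le(1-|W|/n)^v,
   \qquad\text{so}\qquad v\le\frac{L+1}{\log\big(n/(n-|W|)\big)}. \]
Applied to the cluster from Lemma \ref{lem:cluster}, this gives an $O(1)$-cluster
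missing at most $20L\le n/10$ points. A second application gives an $O(1)$-cluster
$W^*$ missing at most $2L/\log(n/20L)\le6L/\log(2+n/L)$ points.

Any even permutation can be multiplied by at most $n-|W^*|$ $3$-cycles so as to
fix every point outside $W^*$. What remains is a product of at most $n$ $3$-cycles
supported in $W^*$. Therefore
\[ \diam(A_n,A)=O\Big(\frac L{\log(2+n/L)}\cdot\frac L{\log n}+n\Big)
   =O(\Phi(n,L)), \]
where the last step uses $L\ge n^{0.6}$.
\end{proof}

\section{Sharpness}\label{sec:sharp}

We end with the lower bound in Theorem \ref{thm:dense}. The sharpness example in
\cite{KL} attaches a path of $3$-cycles to one large symmetric group. We attach a
second symmetric group at the other end, so that many points must cross the path.

\begin{ex}\label{ex}
Let $X=\{1,\dots,s\}$ and $Y=\{s+p+1,\dots,n\}$, where $|Y|\ge s$. Let $H$ be the
group of even permutations in $\Sym(X)\times\Sym(Y)$. Let $A$ consist of $H$ and
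all $3$-cycles on three consecutive points.
\end{ex}

\begin{lem}\label{lem:ex}
The set $A$ generates $A_n$, with $n!/|A|\le2\binom nsn^p$ and
$\diam(A_n,A)\ge sp/4$.
\end{lem}

\begin{proof}
The consecutive $3$-cycles generate $A_n$, and $n!/|H|\le2\binom ns(n-s)_p$.
Define $\eta(x)=0$ on $X$, $\eta(s+i)=i$ for $1\le i\le p$, and $\eta(x)=p+1$ on
$Y$. Put $\Psi(g)=\sum_{x\in X}\eta(gx)$. Left multiplication by an element of $H$
preserves $\Psi$, and left multiplication by a consecutive $3$-cycle changes it by
at most $4$. Now $\Psi(1)=0$, whereas $\Psi(g)=s(p+1)$ for any even permutation
$g$ that sends $X$ into $Y$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:dense}]
If $n\le L\le Kn$ then $\Phi(n,L)=O_K(\Phi(n,n))$, so we may assume $L\le n$. If
$L\le80\log(en)$ then $\Phi(n,L)=O(1)$, and we take $A=A_n$. Otherwise, write
$\kappa=\log(en/L)\ge1$, and use Example \ref{ex} with
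\[ s=\Big\lfloor\frac L{40\kappa}\Big\rfloor,\qquad
   p=\Big\lfloor\frac L{4\log n}\Big\rfloor. \]
The function $x\log(en/x)$ is increasing on $(0,n]$, so
\[ \log\binom ns\le\frac L{40\kappa}\big(\kappa+\log(40\kappa)\big)\le\frac L7. \]
By Lemma \ref{lem:ex} we have $n!/|A|\le2e^{L/7+L/4}\le e^L$, and the diameter is
at least $sp/4=\Omega\big(L^2/(\kappa\log n)\big)=\Omega(\Phi(n,L))$.
\end{proof}

\end{document}
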